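\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\cd}{\mathrm{cd}}
\newcommand{\dl}{\mathrm{dl}}
\newcommand{\GF}{\mathrm{GF}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\begin{document}

\begin{center}
\large \textbf{Character Degrees over Solvable Normal Subgroups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{center}
\textbf{ABSTRACT}
\end{center}

\noindent Let $N$ be a solvable normal subgroup of an arbitrary finite group $G$. Then the derived length of $N$ is at most the number of distinct degrees of the irreducible characters of $G$ whose kernels do not contain $N$. This answers a question of Isaacs and Knutson. The bound also holds for Brauer characters in characteristic not dividing $|N|$, and for $\pi$-parts of degrees when $G$ is $\pi$-separable and $N$ is a $\pi$-group.

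\bigskip

\begin{center}
\textbf{1. Introduction}
\end{center}

Let $N$ be a solvable normal subgroup of a finite group $G$. Write $\cd(G|N)$ for the set of degrees of the irreducible characters of $G$ that do not have $N$ in their kernels. In 1998, Isaacs and Knutson [9, p.~304] asked whether the derived length $\dl(N)$ is always at most $|\cd(G|N)|$.

When $G$ is monomial, Taketa's classical argument shows that the least member of $\cd(G|N)$ is missing from $\cd(G|N')$, and the inequality follows by induction. It would be enough to know that some degree always disappears on passing from $N$ to $N'$. This need not happen: if $G=\mathrm{GL}_2(3)$ and $N=\mathrm{SL}_2(3)$, then both sets equal $\{2,3,4\}$.

Theorem A says that the answer to the question is yes in spite of such examples. With no hypothesis on $G$, the best earlier bound that we know of is quadratic in $|\cd(G|N)|$ [9, Theorem A]. Isaacs and Knutson obtained a linear bound for solvable $G$, and the exact inequality when $N$ is nilpotent or $|\cd(G|N)|\leq 2$.

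\medskip
\noindent \textbf{Theorem A} Let $N$ be a solvable normal subgroup of a finite group $G$. Then $\dl(N)\leq|\cd(G|N)|$. In particular, the derived length of the solvable radical of $G$ is at most the number of irreducible character degrees of $G$.

\medskip
\noindent \textbf{Theorem B} Let $N$ be a solvable normal subgroup of a finite group $G$, and let $\ell$ be a prime not dividing $|N|$. Then the irreducible $\ell$-Brauer characters of $G$ that are nontrivial on $N$ have at least $\dl(N)$ distinct degrees.

\medskip
\noindent \textbf{Theorem C} Let $N$ be a solvable normal $\pi$-subgroup of a finite $\pi$-separable group $G$. Then the degrees of the irreducible $\pi$-partial characters of $G$ that are nontrivial on $N$ have at least $\dl(N)$ distinct $\pi$-parts. In particular, so do the members of $\cd(G|N)$.

\medskip

The question grew out of the Isaacs--Seitz conjecture, which is the case $N=G$. For work on that case see Isaacs [6], Berger [1], Gluck [4] and Keller [10]. Theorem A includes it, but our concern here is to allow any group above $N$, and other kinds of degree.

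We strengthen the induction hypothesis, as in Gluck's work on set-stabilizers [5]. He needs one subset with a small stabilizer, but carries through his induction two such subsets, of different sizes and below a fixed ceiling. Primitive groups of degree at most 9 are then treated by hand. We do something similar with characters in place of subsets, although no theorem of [5] is used. Theorem 4.1 produces $k+1$ different degrees below a ceiling attached to $N^{(k)}$, and the cases left over involve characters of degrees 2, 3, 4, 8 and 9. Two further ideas are older. The study of a character of least degree through a symplectic section goes back to [6] and [1], and the comparison of prime parts of degrees appears in [9]. To deal with nonsolvable $G$ we use Weil representations [3]. The classification of finite simple groups is not needed.

The closest earlier work is a recent preprint of Dastouri [2]. He proves the inequality of Theorem A when $N$ is abelian-by-nilpotent, and when $G$ is solvable and $|N|$ is odd. Theorem C is his Conjecture 1.1, and we follow him in using Fong characters to handle $\pi$-parts. His Conjecture 1.3 would replace the degrees in Theorem B by their $\ell'$-parts. Theorem C gives this for $\ell$-solvable $G$; we do not settle it for other groups. Example 4.2 shows that our bounds can be attained, and that the hypothesis on $\ell$ is needed.

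\bigskip

\begin{center}
\textbf{2. Low Characters}
\end{center}

Throughout, $N$ is a solvable normal subgroup of the finite group $G$, and $N_i=N^{(i)}$. We work in either of two settings.

\begin{enumerate}
\item[(I)] $G$ is $\pi$-separable, $N$ is a $\pi$-group, and $\X=\mathrm{I}_\pi(G)$ is the set of irreducible $\pi$-partial characters. When $\pi$ is the set of all primes, $G$ is arbitrary and $\X=\Irr(G)$.
\item[(II)] $\ell$ is a prime not dividing $|N|$, $\X=\IBr_\ell(G)$, and $\pi$ is the set of all primes.
\end{enumerate}

For $\chi\in\X$ put $\delta(\chi)=\chi(1)_\pi$. For subgroups $K\leq J$ put $\|J:K\|=|J:K|_\pi$. A reader interested only in Theorem A may read these as the ordinary degree and index.

In both settings, Clifford's theorem and the Clifford correspondence hold over normal subgroups of $G$ contained in $N$; see [8, Chapter 3] and [11, Chapter 8]. In setting (I), we need two more facts from [8, Chapter 3]. First, each $\varphi\in\X$ is the restriction to $\pi$-elements of some member of $\Irr(G)$. Second, if $H$ is a Hall $\pi$-subgroup, then $\varphi_H$ has an irreducible constituent $\alpha_\varphi$ of degree $\delta(\varphi)$ that occurs once in $\varphi_H$ and lies under no other member of $\X$. This is a Fong character for $\varphi$.

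\medskip
\noindent \textbf{Lemma 2.1} Let $P$ denote a normal subgroup of $G$ contained in $N$. Let $\theta\in\Irr(P)$ have inertia group $T=I_G(\theta)$.
\begin{enumerate}
\item If $\chi\in\X$ lies over $\theta$, then $\|G:T\|\theta(1)$ divides $\delta(\chi)$.
\item Let $\rho$ be an ordinary character of $J\leq G$. Then
$$\|G:J\|\rho(1)=\delta(\xi_1)+\cdots+\delta(\xi_s)$$
for some $\xi_i\in\X$, not necessarily distinct, such that for every choice of $P$, each $\xi_i$ lies over an irreducible constituent of $(\rho_{J\cap P})^P$.
\item Suppose that $\chi\in\X$ lies over $\theta$ and $\delta(\chi)=\|G:T\|\theta(1)$. Let $\gamma$ be an ordinary character of $T/P$. Suppose that $\gamma$ is irreducible on some subgroup of $T/\ker\gamma$ whose order involves only primes dividing $|N|$. Then some $\chi'\in\X$ over $\theta$ has $\delta(\chi')=\delta(\chi)\gamma(1)$.
\end{enumerate}
\textit{Proof.} Part (1) is Clifford's theorem. For (2) in setting (II), decompose the Brauer character of $\rho^G$. In setting (I), choose $H$ so that $H\cap J$ is a Hall $\pi$-subgroup of $J$. Then $\beta=(\rho_{H\cap J})^H$ has degree $\|G:J\|\rho(1)$. By Frobenius reciprocity,
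$$\beta^G=\sum_{\varphi\in\X}\langle\varphi_H,\beta\rangle\,(\alpha_\varphi)^G,$$
since the two sides have the same inner product with each member of $\Irr(G)$. Hence $\beta(1)=\sum_\varphi\langle\varphi_H,\beta\rangle\delta(\varphi)$, as in [2, Lemma 2.1]. In either setting, each character that occurs shares a constituent on $P$ with $\rho^G$. Since $(\rho^G)_P$ is a sum of $G$-conjugates of $(\rho_{J\cap P})^P$, part (2) follows.

For (3), let $\psi$ be the Clifford correspondent of $\chi$ in $T$, so that $\psi(1)_\pi=\theta(1)$. In setting (II), $\psi$ extends $\theta$, and we put $\hat\theta=\psi$. In setting (I), a Fong character for $\psi$ extends $\theta$ to a Hall $\pi$-subgroup of $T$. For primes outside $\pi$, $\theta$ extends to the preimages of the Sylow subgroups of $T/P$ by coprimeness. Hence $\theta$ has an extension $\hat\theta\in\Irr(T)$ by [7, Corollary 11.31].

Let $S\geq P$ be a minimal subgroup of $T$ that maps onto the given subgroup of $T/\ker\gamma$. Then $(S\cap\ker\gamma)/P$ lies in the Frattini subgroup of $S/P$, so every prime dividing $|S|$ divides $|N|$. By Gallagher's theorem, $\hat\theta\gamma$ is irreducible on $S$. It therefore defines an irreducible partial or Brauer character of $T$ over $\theta$, whose degree is a $\pi$-number. Induce this to $G$ to obtain $\chi'$.

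\medskip

We call the $\xi_i$ in (2) the ``summands'' of $(J,\rho)$. For any prime $r$, some summand has $\delta(\xi_i)_r\leq(\|G:J\|\rho(1))_r$.

Let $\D$ be the set of all $\delta(\chi)$ with $\chi\in\X$ nontrivial on $N$. The ``depth'' of such a $\chi$ is the largest $i$ for which $\chi$ is nontrivial on $N_i$. A ``linear pair of level $i$'' is a pair $(J,\mu)$, where $J\leq G$ and $\mu$ is an ordinary linear character of $J$ that is nontrivial on $J\cap N_i$. Its index is $\|G:J\|$, and its summands have depth at least $i$. For $N_i\neq1$, let $m_i$ be the least index of a linear pair of level $i$. Then $m_0\leq m_1\leq\cdots$.

We say that $\chi$ is ``low'' if it has depth $i\geq1$ and $\delta(\chi)\leq m_{i-1}$. These are the characters that obstruct Taketa's argument.

\medskip
\noindent \textbf{Lemma 2.2} If $J\leq G$ does not contain $N_i$, then $m_i<\|G:J\|$.

\medskip
\noindent \textit{Proof.} Let $K\leq N_i$ be the last term of the derived series of $N$ not contained in $J$. Then $D=J\cap K$ contains $K'$ and is normal in $JK$. Choose a nonprincipal $\lambda\in\Irr(K/D)$, with stabilizer $J_\lambda$ in $J$. The formula $\mu(xy)=\lambda(y)$, for $x\in J_\lambda$ and $y\in K$, defines a linear character of $J_\lambda K$. Since $|J:J_\lambda|<|K:D|$, this pair has index
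$$\|G:JK\|\,\|J:J_\lambda\|<\|G:JK\|\,|K:D|=\|G:J\|.$$

\medskip
\noindent \textit{Notation.} Let $\chi$ be low, of depth $i$. Put $P=N_{i-1}$ and choose an irreducible constituent $\theta$ of $\chi_P$. Put
$$f=\theta(1),\qquad T=I_G(\theta),\qquad u=\|G:T\|,\qquad V=\Irr(P/Z(\theta)).$$
The stabilizer in $T$ of $\lambda\in V$ is denoted $T_\lambda$.

\medskip
\noindent \textbf{Lemma 2.3} With this notation, the following hold.
\begin{enumerate}
\item The constituents of $\chi$ on $N_i$ are linear and $P$-invariant. The set $V$ is a group of $f^2>1$ linear characters of $P$, and carries a $T$-invariant nondegenerate alternating form.
\item Each $\lambda\in V$ extends to a linear character $\hat\lambda$ of $T_\lambda$. If $\lambda\neq1$, then $uf\leq\delta(\chi)\leq m_{i-1}\leq u\|T:T_\lambda\|$.
\item $V$ is an irreducible $T$-module over $\GF(r)$ for some prime $r$, and the constituents of $\chi$ on $N_i$ have order $r$.
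\item Suppose that $i\geq2$ and $N_{i-2}\leq T$. Then $N_{i-2}$ fixes no $\lambda\neq1$ in $V$, and $\delta(\xi)>m_{i-2}$ whenever $\xi\in\X$ lies over such a $\lambda$.
\end{enumerate}
\textit{Proof.} Let $\omega$ be a constituent of $\theta$ on $P'=N_i$. Since $\chi$ has depth $i$, $\omega$ is linear and nonprincipal. We have $\|G:I_G(\omega)\|\leq\delta(\chi)\leq m_{i-1}$, so Lemma 2.2 shows that $P$ fixes $\omega$, and hence all its $G$-conjugates. Thus $P'\leq Z(\theta)$ and $P'\not\leq\ker\theta$. By [7, 2.30 and 2.31], $|P:Z(\theta)|=f^2>1$ and $\theta$ vanishes off $Z(\theta)$. The form $\omega([x,y])$ on $P/Z(\theta)$ is alternating, nondegenerate and $T$-invariant. We use it to identify $P/Z(\theta)$ with $V$. This proves (1).

The group $T$ acts by conjugation on the simple ideal of $\mathbb{C}P$ that belongs to $\theta$. As a $P$-module, this ideal affords $\theta\bar\theta=\sum_{\lambda\in V}\lambda$. Its $\lambda$-eigenspace is therefore a line, on which $T_\lambda$ acts by an extension $\hat\lambda$ of $\lambda$. If $\lambda\neq1$, then $(T_\lambda,\hat\lambda)$ is a linear pair of level $i-1$. This proves (2).

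By (2), every $T$-orbit on $V-\{1\}$ has length at least $f$. If $1<W<V$ were $T$-invariant, then one of $W$ and $W^\perp$ would have order at most $f$, and would contain a shorter orbit. Hence $V$ is irreducible, of exponent $r$ say. Then $\omega([x,y])^r=1$ for all $x,y\in P$, and (3) follows.

For (4), put $L=N_{i-2}$, which centralizes $Z(\theta)/\ker\theta$. If $L$ centralized $V$, we would have $[P,L,L]\leq\ker\theta$. The three subgroups lemma would then give $P'=[L,L,P]\leq\ker\theta$, which is false. Since $V$ is irreducible, $C_V(L)=1$. Lemmas 2.1 and 2.2 now give $\delta(\xi)\geq\|G:I_G(\lambda)\|>m_{i-2}$.

\medskip

We call $r$ the ``prime'' of $\chi$. A ``ceiling'' for $\chi$ is any number
$$\|G:N_T(Y)\|\,|Y|,$$
where $Y$ is a subspace of $V$ with $Y^\perp\leq Y$. Such a subspace has order at least $f$. The set of ceilings does not depend on the choice of $\theta$.

\medskip
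\noindent \textbf{Lemma 2.4} Let $\chi$ be low and let $J\leq G$. Let $\tau$ be a $J$-invariant irreducible character of $Q=J\cap P$. If $\chi$ lies over a constituent of $\tau^P$, then $\chi$ has a ceiling that is at most $\|G:J\|\tau(1)^2$.

\medskip
\noindent \textit{Proof.} Choose $\theta$ over $\tau$, and let $U$ be the image of $Q$ in $V$. Since $\theta$ vanishes off $Z(\theta)$, we have $\langle\theta_Q,\tau\rangle=f\tau(1)/|U|$. Each $J$-conjugate of $\theta$ occurs in $\tau^P$ with this multiplicity. Comparing degrees, and using $|U||U^\perp|=f^2$, we obtain
$$|J:J\cap T|\,|U^\perp|\leq|P:Q|.$$
Since $Q/Z(\tau)$ is abelian, $|Q:Z(\tau)|=\tau(1)^2$. The image of $Z(\tau)$ in $V$ lies in $U\cap U^\perp$. Hence $Y=UU^\perp$ satisfies $Y^\perp\leq Y$ and $|Y|\leq|U^\perp|\tau(1)^2$. Finally, $(J\cap T)P$ normalizes $Y$, and so
\begin{align*}
\|G:N_T(Y)\|\,|Y|&\leq\|G:JP\|\,|J:J\cap T|\,|U^\perp|\tau(1)^2\\
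&\leq\|G:JP\|\,|P:Q|\tau(1)^2=\|G:J\|\tau(1)^2.
\end{align*}

\medskip
\noindent \textbf{Lemma 2.5} Let $\chi$ be low, of depth $i$, with prime $r$ and a ceiling $C$. Then $m_{i-1}<C$. Moreover, for some $\lambda\neq1$ in $V$, the pair $(T_\lambda,\hat\lambda)$ has a summand $\xi$ with
$$\delta(\xi)<C\qquad\text{and}\qquad\delta(\xi)_r<\delta(\chi)_r.$$
The character $\xi$ has depth $i-1$. If it is low, then its prime is $r$ and it has a ceiling less than $C$.

\medskip
\noindent \textit{Proof.} Write $C=ua|Y|$, where $a=\|T:N_T(Y)\|$. We claim that there is $\lambda\neq1$ with $u\|T:T_\lambda\|<C$ and $\|T:T_\lambda\|_r<f$. If $a\geq f$, then $C\geq uf^2$, and we take $\lambda$ in an orbit of length prime to $r$ on $V-\{1\}$. If $a<f$, we take $\lambda\in Y-\{1\}$ in an $N_T(Y)$-orbit whose length $s$ is prime to $r$. Then $\|T:T_\lambda\|$ divides $as$, and $s<|Y|$. This proves the claim.

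It follows that $m_{i-1}<C$, and that some summand $\xi$ of $(T_\lambda,\hat\lambda)$ has $\delta(\xi)<C$ and $\delta(\xi)_r<u_rf\leq\delta(\chi)_r$. As $\xi$ lies over the linear character $\lambda$ of $N_{i-1}$, it has depth $i-1$. Suppose that $\xi$ is low. Its prime is $r$ because $\lambda$ has order $r$. Lemma 2.4, applied to $\xi$ with $J=T_\lambda$ and $\tau$ a restriction of $\hat\lambda$, gives a ceiling at most $\|G:T_\lambda\|<C$.

\bigskip

\begin{center}
\textbf{3. Symplectic Groups}
\end{center}

In this section $V$ is a nondegenerate symplectic space over $\GF(r)$, of order $f^2=r^{2n}$. We let $A$ be any irreducible subgroup of $\Sp(V)$, and $R>1$ a normal nilpotent subgroup of $A$ of class at most 2. Then $r$ does not divide $|R|$ and $C_V(R)=0$. Let $\tau\in\Irr(R)$ be a constituent of the Brauer character of $R$ on $V$, and put $B=I_A(\tau)$.

We use two facts about Weil representations [3].
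\begin{enumerate}
\item[(W1)] For $r$ odd, $\Sp_{2s}(r)$ has a complex representation of degree $r^s$ in which the two eigenspaces of the central involution have dimensions $(r^s\pm1)/2$.
\item[(W2)] For every prime power $q$, the function $x\mapsto(-1)^s(-q)^{\dim\ker(x-1)}$ is a character of $\mathrm{GU}_s(q)$. Here the dimension is over $\GF(q^2)$.
\end{enumerate}
By (W2), every nonprincipal character of the group of $q+1$ scalars in $\mathrm{GU}_s(q)$ has an eigenspace of dimension $(q^s-(-1)^s)/(q+1)>0$ in this representation.

\medskip
\noindent \textbf{Lemma 3.1} We have $|A:B|\tau(1)\leq2n$. If $f\neq2,4$, then $B$ has an ordinary character $\rho$ such that $\rho_R$ is a multiple of $\tau$ and $|A:B|\rho(1)<f$.

\medskip
\noindent \textit{Proof.} Put $Z=Z(\tau)$ and write $\tau_Z=\tau(1)\zeta$. Since $R$ has class at most 2, $\tau$ is the only irreducible character of $R$ over $\zeta$. In particular, $\zeta\neq1$.

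Let $V_1,\ldots,V_t$ be the homogeneous components of $V_R$, with $\tau$ occurring in $V_1$. The cyclic group $Z/\ker\tau$ acts faithfully on $V_1$ and generates a field $F$ of endomorphisms, of order $r^h$ say. The absolutely irreducible constituents of $V_1$ are the $h$ Frobenius conjugates of $\tau$, all with the same multiplicity. Therefore
$$|A:B|\leq th\qquad\text{and}\qquad th\tau(1)\ \text{divides}\ 2n. \eqno(3.1)$$
This gives the first assertion.

Now $B$ stabilizes $V_1$ and centralizes $Z/\ker\tau$, so it acts $F$-linearly on $V_1$, with $Z$ acting by scalars. We will construct a representation of $B$ on which $Z$ acts by $\zeta$; its character is then a multiple of $\tau$ on $R$. The stabilizer of $V_1$ in $A$ is irreducible on $V_1$, so $V_1$ is either totally isotropic or nondegenerate.

Suppose first that $V_1$ is totally isotropic. Then $t\geq2$. Also $|F|\neq4$. Indeed, if $|F|=4$, then $\bar\tau$ is a Frobenius conjugate of $\tau$, and $V_1$ is orthogonal to all the other components. Since $|F|\geq3$, it follows that $h/(|F|-1)\leq1/2$. In the complex permutation module on $V_1-\{0\}$, each character of $F^\times$ has a $B$-invariant eigenspace of dimension $(|V_1|-1)/(|F|-1)$. Let $\rho$ be afforded by one on which $Z$ acts by $\zeta$. Then
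$$|A:B|\rho(1)\leq(t/2)(|V_1|-1)<|V_1|^{t/2}=f.$$

Suppose next that $V_1$ is nondegenerate. Write $|V_1|=g^2$, so that $f=g^t$. If $\zeta$ has order 2, then $r$ is odd and $h=1$, and (W1) gives $\rho$ of degree $(g\pm1)/2$. Otherwise the adjoint map, which inverts the scalars coming from $Z$, is an automorphism of $F$ of order 2. Thus $|F|=q^2$, and $B$ acts on $V_1$ as a subgroup of $\mathrm{GU}_s(q)$, where $q^s=g$. Now (W2) gives $\rho$ of degree at most $(g+1)/(q+1)$.

The ratio $h/(q+1)$ is at most $1/2$ if $r$ is odd, and at most $4/5$ if $r=2$. So for odd $r$ we have $|A:B|\rho(1)\leq t(g+1)/2<g^t$. For $r=2$ we have $|A:B|\rho(1)\leq4t(g+1)/5$, and this is less than $g^t$ because $g^t\geq8$.

\medskip
\noindent \textbf{Lemma 3.2} Suppose that $f\neq2,4$ and $f\leq2n\tau(1)$. Then one of the following holds.
\begin{enumerate}
\item $f=3$ or $f=9$. Here $R$ is an irreducible 2-group with center $\{\pm1\}$, $\tau(1)=2n$, and $\tau$ extends to $A$.
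\item $f=8$. Here $|Z(R)|=3$, and $A$ is a $\{2,3\}$-group that stabilizes a partition of $V-\{0\}$ into sets of sizes 27 and 36.
\end{enumerate}
\textit{Proof.} We keep the notation of the last proof. The degree $e=\tau(1)$ is prime to $r$ and divides $2n$. The inequality $r^n\leq2ne\leq4n^2$ forces $r\leq3$.

If $r=3$, then $(n,e)=(1,2)$ or $(2,4)$. By (3.1), $t=h=1$ and $B=A$. Thus $R$ is absolutely irreducible with center $\{\pm1\}$, and being nilpotent, it is a 2-group. The character $\rho$ constructed above has degree $(f\pm1)/2<2e$, so $\rho_R=\tau$.

If $r=2$, then $n\geq3$ and $e$ is an odd divisor of $n$. This leaves $n=e=3$ and $n=e=5$. In both cases the prime $e$ divides $|R/\ker\tau|$, and hence the order of $\zeta$. If $e=5$, then 4 divides $h$, contrary to (3.1). If $e=3$, then $t=1$ and $h=2$, so $Z(R)$ has order 3 and makes $V$ a 3-dimensional unitary space over $\GF(4)$. Hence $A\leq\Gamma\mathrm{U}_3(2)$. This group has order $2^4\cdot3^4$, and permutes the 27 nonzero isotropic vectors and the 36 nonisotropic vectors.

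\bigskip

\begin{center}
\textbf{4. The General Case}
\end{center}

We return to the notation of Section 2. List the members of $\D$ as $d_1<d_2<\cdots$, with $d_i=\infty$ if $i>|\D|$. Only part (1) of the next theorem is needed for our main results. Part (2) is there to sustain the induction.

\medskip
\noindent \textbf{Theorem 4.1} Let $k\geq0$, with $N_k\neq1$. Then
\begin{enumerate}
\item $d_{k+1}\leq m_k$;
\item $d_{k+1}\leq C$ whenever $C$ is a ceiling for a low character of depth $k$.
\end{enumerate}
\textit{Proof.} We use induction on $k$. When $k=0$, part (1) follows from Lemma 2.1(2), and part (2) is vacuous. Let $k\geq1$. By induction,
$$d_i\leq m_{i-1}\qquad(1\leq i\leq k). \eqno(4.1)$$

We first show that (2) implies (1). Let $\chi$ be a summand of a linear pair of level $k$ and index $m_k$. Then $\delta(\chi)\leq m_k$, and $\chi$ has depth $i\geq k$. If $\delta(\chi)>d_k$, we are done. Otherwise $\delta(\chi)\leq m_{k-1}\leq m_{i-1}$, so $\chi$ is low. By Lemma 2.4 it has a ceiling $C\leq m_k$. Lemma 2.5 gives $m_{i-1}<m_k$, whence $i=k$. Now (2) yields $d_{k+1}\leq C\leq m_k$.

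Assume then that (2) fails. Thus some low character $\chi_k$ of depth $k$, with prime $r$, has a ceiling $C<d_{k+1}$. By Lemma 2.5, $m_{k-1}<C$. Hence the members of $\D$ not exceeding $C$ are exactly $d_1,\ldots,d_k$, and $\delta(\chi_k)\leq d_k$.

We construct characters $\chi_{k-1},\chi_{k-2},\ldots$ as follows. Suppose that $\chi_i$ is low of depth $i$, with prime $r$ and a ceiling at most $C$. Suppose also that $\delta(\chi_i)\leq d_i$, and that $\delta(\chi_h)=d_h$ for $i<h\leq k$. Let $\chi_{i-1}$ be the character that Lemma 2.5 produces from $\chi_i$. Then $\delta(\chi_{i-1})<C$ and
$$\delta(\chi_{i-1})_r<\delta(\chi_i)_r<\cdots<\delta(\chi_k)_r. \eqno(4.2)$$
If $\delta(\chi_i)<d_i$, we stop. If $\delta(\chi_i)=d_i$, then $\delta(\chi_{i-1})$ is none of $d_i,\ldots,d_k$. In this case $i\geq2$ and $\delta(\chi_{i-1})\leq d_{i-1}$. So $\chi_{i-1}$ is low by (4.1), and Lemma 2.5 allows us to continue.

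The process must stop, say at $i=j$. Then $j\geq2$ and $\delta(\chi_j)\leq d_{j-1}$. Put $\chi=\chi_j$, and let $P,\theta,f,T,u,V$ be attached to $\chi$ as in Section 2. Write $f=r^n$ and $L=N_{j-2}$. Choose $Y\leq V$ with $Y^\perp\leq Y$ and
$$ua|Y|\leq C,\qquad\text{where } a=\|T:N_T(Y)\|.$$
The number $\delta(\chi)$ is a multiple of $uf$, and
$$uf\leq\delta(\chi)\leq d_{j-1}\leq m_{j-2}. \eqno(4.3)$$
By Lemma 2.2, $L\leq T$. Lemma 2.3(4) then shows that $C_V(L)=1$, and that
$$\delta(\xi)>m_{j-2}\quad\text{for all $\xi\in\X$ over nonidentity elements of $V$}. \eqno(4.4)$$
Put $y=\delta(\chi_{j-1})$. By (4.2), (4.3) and (4.4), we have $y=d_j$ and $y_r<\delta(\chi)_r$.

Next let $j\leq i<k$, and attach $f',T',u'$ to $\chi_{i+1}$. Since $\delta(\chi_i)\leq d_i\leq m_{i-1}$, Lemma 2.3(4) shows that $T'$ does not contain $N_{i-1}$. Thus $u'>m_{i-1}\geq y$ by Lemma 2.2, and so
$$d_{i+1}=\delta(\chi_{i+1})\geq u'f'>f'y\geq2y. \eqno(4.5)$$
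We have proved the following statement, which we will contradict.

\medskip
\noindent $(*)$ If $z\in\D$ and $d_{j-1}<z\leq C$, then either $z=y$, or $z=d_{i+1}$ with $j\leq i<k$. In the latter case, $z>2y$ and $z_r>\delta(\chi)_r$.

\medskip
Let $A=T/C_T(V)$, an irreducible subgroup of $\Sp(V)$. Since $L'=P$ acts trivially on $V$, the image $\bar L$ of $L$ is a nontrivial abelian normal subgroup of $A$. The prime $r$ and the prime divisors of $|\bar L|$ all divide $|N|$, and so lie in $\pi$.

Suppose that $f\neq2,4$. Let $\alpha$ be any irreducible constituent of the Brauer character of $\bar L$ on $V$, viewed as a nonprincipal linear character of $L$. Apply Lemma 3.1 with $R=\bar L$, and pull $(B,\rho)$ back to $T$. Any summand $\xi$ of the resulting pair lies over $\alpha$, so has depth $j-2$. It also satisfies $\delta(\xi)<uf\leq d_{j-1}$. Hence $j\geq3$ and $\delta(\xi)\leq d_{j-2}$, so $\xi$ is low. By Lemma 2.3(1), $K=N_{j-3}$ fixes $\alpha$.

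As this holds for every $\alpha$, the group $[L,K\cap T]$ centralizes $V$. Now let $R$ be the image of $K\cap T$ in $A$. Then $R$ is normal in $A$, and $R'\leq\bar L\leq Z(R)$. Apply Lemma 3.1 again, to this $R$, obtaining $\tau$, $B$ and $\rho$. Let $J$ be the preimage of $B$ in $T$, so that $J\cap K=T\cap K$. A summand $\xi$ of $(J,\rho)$ is low of depth $j-2$, just as before, and it lies over a constituent of $\tau^K$. By Lemma 2.4, $\xi$ has a ceiling at most $\|G:J\|\tau(1)^2\leq2n\tau(1)u$. Part (2) of the theorem for $j-2$ gives
$$uf\leq d_{j-1}\leq2n\tau(1)u. \eqno(4.6)$$
Thus Lemma 3.2 applies. Only the cases $f=2,3,4,8,9$ remain.

Suppose that $f=3$ or $f=9$. Then $\bar L=\{\pm1\}$. By (4.6), $\delta(\chi)\leq d_{j-1}\leq4n^2u<2fu$, so $\delta(\chi)=fu$. Lemma 2.1(3), applied to an extension of $\tau$ to $A$, shows that $z=2nfu$ lies in $\D$. We have $z>4n^2u\geq d_{j-1}$ and $z_3=\delta(\chi)_3>y_3$. Hence $z>C$ by $(*)$, and so $a|Y|<2nf$. In particular $Y\neq V$. Since $R$ is an irreducible normal 2-subgroup of $A$, the number $a$ is even. This forces $f=|Y|=9$ and $a=2$. The stabilizer in $N_T(Y)$ of a 1-dimensional subspace of $Y$ has index at most 4, and acts on that subspace by a linear character that is nontrivial on $L$. Therefore $m_{j-2}\leq8u$, contrary to (4.3).

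Suppose that $f=8$. Then $|\bar L|=3$ and $A$ is a $\pi$-group. For $\lambda\neq1$ in $V$, the $L$-conjugates of $\lambda$ are the nonidentity elements of a group $W$ of order 4. As $L$ is normal in $G$, the stabilizer $M$ of $W$ in $G$ contains $I_G(\lambda)$, and does so with index 3. The group induced by $M$ on $W$ is $Z_3$ or $S_3$. So a subgroup of index at most 2 in $M$ gives a linear pair of level $j-2$. It follows that
$$\|G:I_G(\lambda)\|=3\|G:M\|\geq3m_{j-2}/2\geq12u.$$
Hence $y\geq12u$, and every $T$-orbit on $V-\{1\}$ has length at least 12.

We check that $C\geq64u$ in this case. This is clear if $Y=V$. If $|Y|$ is 32 or 16, then $a(|Y^\perp|-1)\geq12$, so $a\geq4$. If $|Y|=8$, then $L$ does not normalize $Y$, so $ua>m_{j-2}\geq8u$ by Lemma 2.2.

Now apply Lemma 2.1(2) to one pair $(T_\lambda,\hat\lambda)$ from each orbit. By Lemma 3.2(2), each of $27u$ and $36u$ becomes a sum of numbers $\delta(\xi)$, with $\xi$ as in (4.4). By $(*)$, every term equals $y$ or exceeds $2y$. Each sum has a term whose 2-part is at most $4u_2<\delta(\chi)_2$, and this term must be $y$. Since $3y\geq36u$, no other term can exceed $2y$. Thus $y$ divides both $27u$ and $36u$, which is impossible because $y\geq12u$.

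Suppose that $f=2$. Then $|\bar L|=3$ and $A\leq S_3$. The preimage of $\bar L$ in $T$ gives a linear pair of level $j-2$ and index $|A:\bar L|u$. By (4.3), $A=S_3$ and $\delta(\chi)=2u$. The pairs $(T_\lambda,\hat\lambda)$ have index $3u$, and their summands satisfy $\delta(\xi)>2u$ by (4.4). Hence $y=3u$. Lemma 2.1(3), applied to the character of degree 2 of $A$, gives $4u\in\D$. Finally $C\geq4u$, since $a=3$ when $Y\neq V$. As $y<4u<2y$, this contradicts $(*)$.

We are left with $f=4$. Now $\bar L$ is an abelian subgroup of odd order in $\Sp_4(2)\cong S_6$, so its order is 3, 9 or 5. If $|\bar L|=3$, then $\bar L$ makes $V$ a 2-dimensional space over $\GF(4)$. The determinant on $C_A(\bar L)$ is nontrivial on $\bar L$, so $m_{j-2}\leq2u$, contrary to (4.3).

If $|\bar L|=9$, then $V$ is the orthogonal sum of two nondegenerate planes, and these are its only proper nontrivial $L$-submodules. Hence either $Y=V$ or 3 divides $a$, and so $C\geq12u$. The group $A$ permutes the two planes. It is thus a $\{2,3\}$-group that stabilizes a partition of $V-\{1\}$ into sets of sizes 6 and 9. As above, $6u$ and $9u$ are sums of numbers $\delta(\xi)$, all greater than $m_{j-2}\geq4u$. So $6u\in\D$, while some term of the second sum has 2-part at most $u_2$. These two members of $\D$ are distinct, and both have 2-part less than $\delta(\chi)_2$. This contradicts $(*)$.

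Finally, let $|\bar L|=5$. Then $L$ is irreducible on $V$, so either $Y=V$ or 5 divides $a$. Hence $C\geq16u$. The normalizer of $\bar L$ in $S_6$ is a Frobenius group of order 20. As in the case $f=2$, (4.3) forces $A$ to be this whole group and $\delta(\chi)$ to be $4u$. The orbits of $A$ on $V-\{1\}$ have lengths 5 and 10. By (4.4), the first gives $5u\in\D$, and then $y=5u$ by $(*)$.

If $3\notin\pi$, we use Lemma 2.1(3) to see that $16u\in\D$. By $(*)$, $16u=d_{i+1}$ for some $i$ with $j\leq i<k$. By (4.5), the corresponding $f'$ is less than $16/5$, so $f'=2$. Then $T'$ acts irreducibly on a group of order 4, with an orbit of length 3. The $\pi$-part of this length is less than $f'$, contrary to Lemma 2.3(2).

If $3\in\pi$, let $M\geq T$ be the stabilizer in $G$ of the set $V$. For $\lambda\neq1$ in $V$, the $L$-conjugates of $\lambda$ generate $V$, so $I_G(\lambda)\leq M$. The group $\bar M$ induced by $M$ on $V$ normalizes $\bar L$, and so lies in $\Gamma\mathrm{L}_1(16)$, a $\pi$-group of order 60. Since $C_{\bar M}(\bar L)$ is cyclic, of index at most 4 in $\bar M$, we have $4u\leq m_{j-2}\leq4\|G:M\|$. Hence $\|M:T\|=1$, and $\bar M=A$. For $\lambda$ in the orbit of length 10, we conclude that $\|G:I_G(\lambda)\|=\|G:T_\lambda\|=10u$. Parts (1) and (2) of Lemma 2.1 now give $10u\in\D$. Since $10u=2y\leq C$, this contradicts $(*)$ and completes the proof.

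\medskip
\noindent \textbf{Theorems A, B and C} In settings (I) and (II), $\dl(N)\leq|\D|$.

\medskip
\noindent \textit{Proof.} We may assume that $N\neq1$. With $k=\dl(N)-1$, Theorem 4.1 shows that $d_{k+1}$ is finite, as required. Theorem A is setting (I) with $\pi$ the set of all primes, and Theorem B is setting (II). Theorem C is setting (I) in general. Its last sentence holds because each member of $\mathrm{I}_\pi(G)$ lifts to an ordinary irreducible character with the same degree and the same restriction to $N$.

\medskip
\noindent \textbf{Example 4.2} The pair $G=\mathrm{GL}_2(3)$, $N=\mathrm{SL}_2(3)$ gives equality in Theorem A, and in Theorem B for $\ell\geq5$.

For Theorem C, let $P$ be a Sylow 2-subgroup of $\mathrm{PSU}_3(4)$, and let $G=P\rtimes\Gamma\mathrm{L}_1(16)$ be its normalizer in the full automorphism group. Take $N=P\rtimes Z_5$, which has derived length 3. The members of $\Irr(G)$ of depth 0 have degree 4, and those of depth 1 have degree 15. The three characters of $P$ of degree 4 are conjugate in $G$. Each extends to its inertia group, whose quotient by $P$ is Frobenius of order 20. So the characters of depth 2 have degrees 12 and 48. Thus $|\cd(G|N)|=4$, but for $\pi=\{2,5\}$ there are just three $\pi$-parts, namely 4, 5 and 16. Here Theorem C is sharp although Theorem A is not.

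In Theorem B, it is not enough to assume that $O_\ell(N)=1$. Let $\ell=2$ and let $G=N$ be the Frobenius group $(Z_3\times Z_3)\rtimes Q_8$. Then $\dl(N)=3$, but the only nonprincipal irreducible Brauer character has degree 8.

\bigskip

\begin{center}
\textbf{References}
\end{center}

\noindent \textbf{1}. T. R. Berger, Characters and derived length in groups of odd order, J. Algebra 39(1976), 199--207.

\medskip
\noindent \textbf{2}. K. Dastouri, Canonical and Brauer character degrees relative to normal subgroups, arXiv: 2612.06490.

\medskip
\noindent \textbf{3}. P. G\'erardin, Weil representations associated to finite fields, J. Algebra 46(1977), 54--101.

\medskip
\noindent \textbf{4}. D. Gluck, Bounding the number of character degrees of a solvable group, J. London Math. Soc. (2) 31(1985), 457--462.

\medskip
\noindent \textbf{5}. D. Gluck, Set-stabilizers in solvable permutation groups, J. Group Theory 28(2025), 1297--1305.

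\medskip
\noindent \textbf{6}. I. M. Isaacs, Character degrees and derived length of a solvable group, Canad. J. Math. 27(1975), 146--151.

\medskip
\noindent \textbf{7}. I. M. Isaacs, Character theory of finite groups, Academic Press, New York, 1976.

\medskip
\noindent \textbf{8}. I. M. Isaacs, Characters of solvable groups, American Mathematical Society, Providence, 2018.

\medskip
\noindent \textbf{9}. I. M. Isaacs and G. Knutson, Irreducible character degrees and normal subgroups, J. Algebra 199(1998), 302--326.

\medskip
\noindent \textbf{10}. T. M. Keller, Orbit sizes and character degrees, III, J. Reine Angew. Math. 545(2002), 1--17.

\medskip
\noindent \textbf{11}. G. Navarro, Characters and blocks of finite groups, Cambridge University Press, Cambridge, 1998.

\end{document}
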